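\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}
\title[Branch points of minimal graphs]{Branch points of continuous minimal graphs in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find H\"older continuous solutions to the minimal surface system in dimension three and codimension two whose graphs have an isolated singular point of any integer density $q\geq2$. In codimension four the graphs can be taken associative, hence volume minimizing. The H\"older exponents exceed $1/3$ and can be arbitrarily close to $1/2$. Nearby smooth solutions rule out gradient and curvature estimates, even under uniform volume and H\"older bounds. A solution with an irrational H\"older exponent is given in dimension four.
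\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a continuous minimal graph of dimension three need not be a smooth submanifold. The equation is the minimal surface system for $U:B_1\subset\R^n\to\R^k$,
\begin{equation}\label{MSS}
\sum_{i,j=1}^n\partial_i\left(\sqrt{\det g}\;g^{ij}\partial_jU\right)=0,\qquad g=I+(DU)^TDU.
\end{equation}
By a \emph{singular solution} we mean a continuous map $U$, analytic except at the origin, whose graph has finite volume and is stationary in $B_1\times\R^k$. Such a map satisfies (\ref{MSS}) in the integral sense on all of $B_1$.

Barbosa [B] and Fischer-Colbrie [FC] showed that stationary \emph{Lipschitz} graphs are analytic when $n=3$. Below the Lipschitz class, Nadirashvili--Vl\u{a}du\c{t} [NV] and Wang--Yuan [WY] found singular solutions with $n=k=3$ and H\"older exponents $1/3,1/5,\dots$. These are gradients of solutions to the special Lagrangian equation
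\begin{equation}\label{sLag}
\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta .
\end{equation}
Their graphs are analytic submanifolds with a vertical tangent, so the singularity disappears after a rotation. The singularities in our main theorem persist in every coordinate system.

\begin{theorem}\label{T1}
Let $q\geq2$ and $m\geq1$ be integers, and set
\[
\alpha=\frac{q}{2mq+1},\qquad p_*=\frac{6mq+2}{2mq+1-q}.
\]
There is a singular solution $U$ to (\ref{MSS}) with $n=3$, $k=2$ and $U(0)=0$ such that:
\begin{enumerate}
\item[(a)] the graph of $U$ has a unique tangent cone at the origin, a three dimensional plane with multiplicity $q$;
\item[(b)] $U\in C^{\alpha}(B_1)\cap W^{1,p}(B_1)$ for all $p<p_*$, and $U$ is not $C^\beta$ near the origin for any $\beta>\alpha$.
\end{enumerate}
There is also a singular solution with $n=3$ and $k=4$ which satisfies (a) and (b), and whose graph is associative in $\R^7$, hence volume minimizing.
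\end{theorem}

For $m=1$ the exponents are $\alpha=2/5,3/7,4/9,\dots$, and $p_*\to6$ as $q\to\infty$. Thus branch points occur in $C^\alpha\cap W^{1,p}$ for every $\alpha<1/2$ and $p<6$. Opening the branch point gives smooth solutions.

\begin{theorem}\label{T2}
Each map $U$ in Theorem \ref{T1} is the uniform limit, as $\varepsilon\to0^+$, of analytic solutions $U^\varepsilon$ to (\ref{MSS}) in $B_1$, with associative graphs when $k=4$. The norms $\|U^\varepsilon\|_{C^\alpha(B_1)}$ and the volumes of the graphs stay bounded, while
\[
\sup_{B_{1/2}}|DU^\varepsilon|\to\infty\qquad\text{and}\qquad\sup_{B_{1/2}}|A^\varepsilon|\to\infty .
\]
Here $A^\varepsilon$ is the second fundamental form of the graph of $U^\varepsilon$.
\end{theorem}

A separate and shorter argument produces an exponent which is not rational.

\begin{theorem}\label{T3}
Let $\alpha=\sqrt{46}/(3\sqrt{46}-8)=0.549\ldots$. There is a singular solution $U\in C^\alpha(B_1)$ to (\ref{MSS}) with $n=4$ and $k=9$ which is not $C^\beta$ near the origin for any $\beta>\alpha$.
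\end{theorem}

The pair $(n,k)=(3,2)$ is the first one where Theorem \ref{T1} can hold. For $k=1$ one has the gradient estimate of Bombieri--De Giorgi--Miranda [BDM]. For $n=2$ one has Lewy's theorem [Le] that injective planar harmonic maps have nonvanishing Jacobian. (Its linear analogue in three variables is false, by Wood [Wo].) Adding dummy variables to our examples gives continuous minimal graphs with geometric singular sets of dimension $n-3$. For Lipschitz graphs the sharp bound is $n-4$; see [LO], [D].

These results bear on three questions raised by Wang and Yuan in [WY].

The first asks for gradient estimates when $k=2$ and $n\geq3$. A bound on the height alone is insufficient for a simple reason. The deformed catenoids (cf. [HO])
\[
U=e^{ijx_1}\cosh\big(x_2/\sqrt{1+j^{-2}}\,\big)
\]
stay bounded on $B_1$ as $j\to\infty$, while their gradients and volumes blow up. Theorem \ref{T2} shows that the estimate still fails when the volume and a H\"older norm are controlled, and that the curvature estimate fails with it.

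The second asks whether solutions to (\ref{sLag}) can have gradients with H\"older exponents other than odd reciprocals, in particular irrational ones. Theorems \ref{T1} and \ref{T3} answer both parts affirmatively for the system (\ref{MSS}).

The third is the conjecture that $C^{1,\alpha}$ solutions to (\ref{sLag}) with $n=3$ and $\alpha>1/3$ are analytic. Fan [F] proved it for semi-convex solutions in $W^{2,1}$. In dimension five the analogous statement fails, by the $C^{1,1}$ solution of Bhattacharya--Orriols--Skorobogatova [BOS]. The number $1/3$ is the limit of what rotating a smooth submanifold can produce: if a smooth curve $\gamma$ has a vertical unit tangent at $0$, then $\gamma(\pm h)$ are about $2h$ apart, while their projections are $O(h^3)$ apart. Now (\ref{sLag}) with $n=3$ and $\Theta=0$ is the case of the associative graph equation in which $U$ is a gradient [HL]. By Theorem \ref{T1} with $m=1$, the conjecture is false for associative graphs.

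We stress that our examples are not gradient graphs. For equation (\ref{sLag}) itself we settle neither the second question nor the third. What we show is that a proof of the conjecture has to use more than the graph property and a calibration.

Isolated singularities modelled on branched covers of a plane were found for special Lagrangian $3$-folds by Joyce [J], through an evolution equation that Lotay [Lo] extended to associative $3$-folds. We use that equation when $k=4$. Branched multi-valued minimal graphs are also well studied; see [FMM] and its references. The new feature here is that the branched submanifold is a \emph{single-valued} graph over another plane. Singularities of a different kind, with vertical pieces that are not minimal, were constructed by Mooney and Savin for (\ref{sLag}) in [MS1], and for limits of graphs with $(n,k)=(3,2)$ in [MS2].

Here is the idea. The map $(w,s)\mapsto(w^q,s)$ covers $\C\times\R$ with degree $q$. On this cover the function $sw$ is harmonic, and it is injective in $w$ except on the slice $s=0$, which it collapses. We add a second harmonic function which restricts to $i|w|^{2mq}w$ on that slice. To leading order the result is
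\begin{equation}\label{model}
x_1+ix_2=\left(s+i|w|^{2mq}\right)w,\qquad x_3=s,\qquad U=w^q.
\end{equation}
As $s$ changes sign, each circle $|w|=\mathrm{const}$ now makes a half turn instead of collapsing. So $(w,s)\mapsto x$ is a homeomorphism, and $U$ is a function of $x$. In Section 2 we realize (\ref{model}) as the leading part of an exact solution. The induced metric degenerates at the origin, and we therefore work in a gauge where the system is polynomial and Cauchy-Kowalevskaya still applies. In Section 3 we check that the higher order terms preserve injectivity. Replacing $|w|^{2mq}$ by $|w|^{2mq}+\varepsilon$ gives the smooth solutions of Section 4. Section 5 is independent of the others.

We do not know whether singular solutions with $n=3$ can be of class $C^{1/2}$.

\section{Cauchy-Kowalevskaya through a branch point}

Fix $q$ and $m$, and put $M=2mq$, $N=M+1$. Write $x=(x',x_3)\in\C\times\R$, and regard $\C$ as the first factor of $\R^k=\C^{k/2}$. The parameters are $w=\sigma+i\tau\in\C$ and $s,\varepsilon\in\R$. We assign the weights
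\[
1\ \text{ to }\sigma,\tau,\qquad q\ \text{ to }s,\qquad M\ \text{ to }\varepsilon .
\]
The symbol $[j]$ stands for a real analytic map, defined near the origin, all of whose Taylor monomials have weight at least $j$.

The Laplacian of the branched cover is a multiple of
\[
\mathcal L=\partial_\sigma^2+\partial_\tau^2+q^2|w|^{2q-2}\partial_s^2 .
\]
Let
\[
\varphi=i(T+\varepsilon)w,\qquad T=\sum_{j=0}^mc_j|w|^{2q(m-j)}s^{2j},
\]
where $c_0=1$ and, with $l=q(m-j)$,
\[
c_{j+1}=-\frac{4l(l+1)}{q^2(2j+2)(2j+1)}\,c_j .
\]
Then $\varphi$ is homogeneous of weight $N$. Since $\Delta_w(|w|^{2l}w)=4l(l+1)|w|^{2l-2}w$, we have $\mathcal L\varphi=0$. As $T$ is even in $\tau$,
\begin{equation}\label{CR}
\varphi_\tau=i\varphi_\sigma+b\,\theta\quad\text{on }\tau=0,\qquad\text{where }\ b=qw^{q-1},\quad\theta=\frac{\sigma T_\sigma}{q\sigma^{q-1}}\Big|_{\tau=0}.
\end{equation}
Note that $\theta$ is a real polynomial in $(\sigma,s)$ of weight $N-q$.

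We also use the conformal map into the unit sphere
\[
\nu(w)=(\nu',\nu_3)=\frac{(w,\ 1-|w|^2/4)}{1+|w|^2/4}.
\]
It satisfies $\nu_\tau=\nu\times\nu_\sigma$ and $\Delta_w\nu=-2|\nu_\sigma|^2\nu$.

For $k=2$ and for $k=4$ we construct a real analytic map
\[
\Phi(w,s,\varepsilon)=(x',x_3,y)\in\C\times\R\times\R^k,
\]
defined near the origin, with the following two properties.

\medskip
\noindent\textbf{Property 2.1.} For each $\varepsilon$, the map $\Phi(\cdot,\cdot,\varepsilon)$ is minimal wherever it is an immersion. If $k=4$, it is associative there.

\medskip
\noindent\textbf{Property 2.2.} There is an analytic map $Y(w)=w^q+O(|w|^{q+1})$ such that, with $\Phi^0=(s\nu(w),Y(w))$,
\[
\Phi=\Phi^0+[N]\qquad\text{and}\qquad x'=s\nu'+\varphi+[N+1].
\]

Steps 1--3 treat $k=2$, and Step 4 treats $k=4$.

\medskip
\noindent\textbf{Step 1.} \emph{The gauge.} Let $j,l$ range over $\{\sigma,s\}$, with the summation convention. Let $h$ be the determinant and $H^{jl}$ the cofactor matrix of $(\langle\Phi_j,\Phi_l\rangle)$, so that
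\[
H^{\sigma\sigma}=|\Phi_s|^2,\qquad H^{\sigma s}=-\langle\Phi_\sigma,\Phi_s\rangle,\qquad H^{ss}=|\Phi_\sigma|^2 .
\]
Consider the system
\begin{equation}\label{E}
L_\Phi\Phi=0,\qquad L_\Phi=\partial_\tau^2+\partial_j\big(H^{jl}\partial_l\big),
\end{equation}
with the constraints
\begin{equation}\label{con}
C_l:=\langle\Phi_\tau,\Phi_l\rangle=0,\qquad C_0:=\tfrac12\left(|\Phi_\tau|^2-h\right)=0 .
\end{equation}
This is the Euclidean form of a standard gauge for relativistic membranes; cf. [H]. System (\ref{E}) is polynomial and solved for $\Phi_{\tau\tau}$. So Cauchy-Kowalevskaya gives an analytic solution for any analytic data on $\tau=0$, whether or not $h$ vanishes. We treat $\varepsilon$ as one more independent variable.

Every derivative $\partial$ satisfies $\frac12\partial h=H^{jl}\langle\partial\Phi_j,\Phi_l\rangle$. Together with the cofactor identity, this gives $\langle\Phi_{\tau\tau},\Phi_l\rangle=-\frac12\partial_lh$ for solutions to (\ref{E}), and then
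\[
\partial_\tau C_l=\partial_lC_0,\qquad\partial_\tau C_0=-\partial_j\big(H^{jl}C_l\big).
\]
By uniqueness of analytic solutions to this linear system, (\ref{con}) holds everywhere once it holds on $\tau=0$. In that case the induced metric $g$ is block diagonal with $g_{\tau\tau}=h$, and $\sqrt{\det g}=h$. Where $\Phi$ is an immersion we have $h>0$ and $L_\Phi=h\Delta_g$. Hence Property 2.1 holds for any data satisfying (\ref{con}).

Take $Y=w^q$. Then $\Phi^0$ solves (\ref{E}), because $|\Phi^0_s|=1$, $\Phi^0_s\perp\Phi^0_\sigma$, and
\[
\Delta_w\Phi^0+\partial_s\left[\left(s^2|\nu_\sigma|^2+|b|^2\right)(\nu,0)\right]=0 .
\]

\medskip
\noindent\textbf{Step 2.} \emph{The data.} Throughout this step $\tau=0$, so $b$ is real. Set
\[
\Phi=(X,\sigma^q),\qquad X=s\nu+(\varphi,0).
\]
Then $\Phi_s=(X_s,0)$ and $\Phi_\sigma=(X_\sigma,b)$. Choose an analytic positive orthonormal frame $E_1,E_2,E_3=X_s/|X_s|$ of $\R^3$ which is the standard frame at the origin. Put $a=\langle X_\sigma,E_1\rangle+i\langle X_\sigma,E_2\rangle$, and define two vectors in $\R^3\times\C$ by
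\[
V=\left(X_s\times X_\sigma,\ i|X_s|b\right),\qquad W=|X_s|\left(bE_1,\ -\bar a\right).
\]
Use $E_1,E_2$ to identify $\Phi_s^\perp$ with $\C^2$. The projection of $\Phi_\sigma$ is then $(a,b)$, while $V=|X_s|(ia,ib)$ and $W=|X_s|(b,-\bar a)$. Thus $V$ and $W$ are orthogonal to each other and to $\Phi_\sigma,\Phi_s$, and
\[
|V|^2=|W|^2=|X_s|^2(|a|^2+b^2)=h .
\]
Consequently the analytic datum
\[
\Phi_\tau=\cos\theta\;V+\sin\theta\;W
\]
satisfies (\ref{con}). Let $\Phi$ be the resulting solution to (\ref{E}).

We have $X_s=\nu+[N-q]$, $X_\sigma=s\nu_\sigma+(\varphi_\sigma,0)$ and $a=[q]$. In $\C\times\R\times\C$ this gives
\[
V=\Phi^0_\tau+\left(i\varphi_\sigma+[N],\ [N],\ [N-1]\right),\qquad\sin\theta\;W=(b\theta,0,0)+[N].
\]
Also $(1-\cos\theta)V=[2N-q-1]=[N]$. By (\ref{CR}), the difference $\psi=\Phi-\Phi^0$ has the data
\begin{equation}\label{data}
\psi=\left(\varphi,\ [N],\ [N]\right),\qquad\psi_\tau=\left(\varphi_\tau+[N],\ [N-1],\ [N-1]\right).
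\end{equation}

\medskip
\noindent\textbf{Step 3.} \emph{The expansion.} The expression $\partial_j(H^{jl}\Phi_l)$ is trilinear in $\Phi$. Each of its terms contains two $\sigma$ derivatives, two $s$ derivatives and no $\tau$ derivative. So it lowers the total weight by $2+2q$. Recall that $\Phi^0=[q]$. If $\psi=[N]$ modulo $\tau^{r}$, it follows that $\psi_{\tau\tau}=[N-2]$ modulo $\tau^{r}$. Then $\psi=[N]$ modulo $\tau^{r+2}$, by (\ref{data}). Induction on $r$ gives $\psi=[N]$.

In particular $\Phi=(0,s,w^q)+[q+1]$, and
\[
H^{\sigma\sigma}=1+[1],\qquad H^{\sigma s}=[q],\qquad H^{ss}=|b|^2+[2q-1].
\]
So $L_\Phi-\mathcal L$ maps $[N]$ into $[N-1]$. The three coefficients differ from those of $\Phi^0$ by $[N-q]$, $[N-1]$ and $[N+q-2]$ respectively. So $L_\Phi-L_{\Phi^0}$ maps $[q+1]$ into $[N-1]$.

Now take the first component of
\[
L_\Phi\psi=-(L_\Phi-L_{\Phi^0})\Phi^0,
\]
and note that $s\nu'=[q+1]$. We find that $\mathcal L$ annihilates the weight $N$ part of $x'-s\nu'$. By (\ref{data}) this polynomial has the same Cauchy data as $\varphi$, so it equals $\varphi$. This proves Property 2.2 for $k=2$.

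\medskip
\noindent\textbf{Step 4.} \emph{The associative case.} View $\R^7$ as $\C^3\times\R$, with coordinates $(x',y_1,y_2)$ and $x_3$. Let $\omega$ be the K\"ahler form of $\C^3$. The associative calibration [HL] is
\[
dx_3\wedge\omega+\operatorname{Re}(dx'\wedge dy_1\wedge dy_2).
\]
For $A,B\in\C^3$, its cross product is given by
\[
e_3\times A=iA,\qquad A\times B=\overline{A\times_\C B}+\omega(A,B)e_3,
\]
where $e_3=\partial_{x_3}$ and $\times_\C$ is the complex bilinear vector product. It restricts to the usual cross product on the $x$ space $\R^3$, and it maps $\R^3\times\R^4$ into the $y$ space $\R^4$. We solve
\begin{equation}\label{EA}
\Phi_\tau=\Phi_s\times\Phi_\sigma
\end{equation}
by Cauchy-Kowalevskaya. Two independent vectors and their cross product span an associative plane, so Property 2.1 holds for any data.

Let $Y(w)\in\C^2$ solve $Y_\tau=\nu\times Y_\sigma$ with $Y(\sigma)=(\sigma^q,0)$. Then $Y=O(|w|^q)$, and its part of degree $q$ solves $Y_\tau=iY_\sigma$. Hence $Y=(w^q,0)+O(|w|^{q+1})$. Since $\nu_\tau=\nu\times\nu_\sigma$, the map $\Phi^0=(s\nu,Y)$ solves (\ref{EA}).

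Let $\Phi=\Phi^0+\psi$ be the solution to (\ref{EA}) with the following data on $\tau=0$. The $x'$ component of $\psi$ is $\varphi$, the $y_2$ component is $-\int_0^s\theta\,ds$, and the other components vanish. These data have weight $N$. The right side of (\ref{EA}) is bilinear and lowers the total weight by $q+1$. So the induction of Step 3 again gives $\psi=[N]$.

The weight $N$ part $\dot\psi$ of $\psi$ satisfies
\[
\dot\psi_\tau=e_3\times\dot\psi_\sigma+\dot\psi_s\times B,\qquad B=(0,b,0)\in\C^3 .
\]
For its $x'$ component $\xi$ and its $y_2$ component $\eta$, this reads
\[
(\partial_\tau-i\partial_\sigma)\xi=-\bar b\,\bar\eta_s,\qquad(\partial_\tau+i\partial_\sigma)\bar\eta=b\,\xi_s .
\]
Apply $\partial_\tau+i\partial_\sigma$, which annihilates $\bar b$, to the first equation. We obtain $\mathcal L\xi=0$. On $\tau=0$ we have $\xi=\varphi$ and $\xi_\tau=i\varphi_\sigma+b\theta=\varphi_\tau$. Therefore $\xi=\varphi$, which proves Property 2.2 for $k=4$.

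\section{Project to a single-valued graph: proof of Theorem \ref{T1}}

Only Properties 2.1 and 2.2 are used from now on, so the cases $k=2$ and $k=4$ are handled together. We take $\varepsilon\geq0$ small. The positive constants $c,C$ do not depend on $\varepsilon$.

\medskip
\noindent\textbf{Step 1.} Raise the weight of $s$ from $q$ to $M$, and write $\{j\}$ in place of $[j]$ for the new weights. Every $[j]$ is a $\{j\}$. The terms of $\varphi$ containing $s$ are $\{2M+1\}$, and $s\nu'=sw+\{N+2\}$. So Property 2.2 gives
\[
x'=(s+i\varepsilon+i|w|^M)w+\{N+1\},\qquad x_3=s+\{N\}.
\]
By the inverse function theorem we may use $t=x_3$ as a parameter in place of $s$. Giving $t$ the weight $M$, we have $s=t+\{N\}$. Thus
\begin{equation}\label{F}
\begin{aligned}
x'&=F(w,t,\varepsilon)=(t+i\varepsilon+i|w|^M)w+\{N+1\},\\
y&=Y(w)+\{N\}.
\end{aligned}
\end{equation}
Let $\rho=|w|+(|t|+\varepsilon)^{1/M}$. Any $\{j\}$ is $O(\rho^j)$ near the origin, and hence
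\begin{equation}\label{bounds}
|D_wF|\leq C\rho^M,\qquad|F_t|\leq C\rho,\qquad|D_wy|\leq C\rho^{q-1},\qquad|y_t|\leq C .
\end{equation}

\medskip
\noindent\textbf{Step 2.} The graph property rests on the following estimate.

\begin{proposition}\label{P}
There is $r_0>0$ such that, for $|w_1|,|w_2|\leq r_0$ and $|t|,\varepsilon\leq r_0^M$,
\[
|F(w_1,t,\varepsilon)-F(w_2,t,\varepsilon)|\geq c\,\rho^M|w_1-w_2|.
\]
Here $\rho$ denotes the larger of its values at the two points.
\end{proposition}

\begin{proof}
The map $(\varepsilon+|w|^M)w$ is the gradient of $K=\frac\varepsilon2|w|^2+\frac1{M+2}|w|^{M+2}$. Let $v=w_1-w_2$. Let $S$ and $\mu$ be the averages of $D^2K$ and of $\varepsilon+|w|^M$ over the segment from $w_2$ to $w_1$. Then $\mu I\leq S\leq N\mu I$.

The increment of the leading term in (\ref{F}) is $tv+iSv$. Pairing it with $iv$ shows that its length is at least $\mu|v|$. By the triangle inequality its length is also at least $(|t|-N\mu)|v|$. Combining the two bounds,
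\[
|tv+iSv|\geq\frac{|t|+\mu}{N+2}\,|v| .
\]
On a quarter of the segment we have $|w|\geq\frac12\max(|w_1|,|w_2|)$. Therefore $|t|+\mu\geq c\rho^M$. The increment of the remainder $\{N+1\}$ is at most $C\rho^{M+1}|v|$, which is absorbed when $r_0$ is small.
\end{proof}

Thus $F(\cdot,t,\varepsilon)$ is injective on $\{|w|\leq r_0\}$, and its differential is invertible wherever $\rho>0$. It maps the circle $|w|=r_0$ to distance at least $cr_0^N$ from $F(0,t,\varepsilon)$. By invariance of domain, its image contains the disc of that radius about $F(0,t,\varepsilon)$. Moreover $|F(0,t,\varepsilon)|\leq C(|t|+\varepsilon)$.

Hence there is $r_1>0$ such that, for all small $\varepsilon\geq0$, the map $(w,t)\mapsto x=(F,t)$ has a continuous inverse on $B_{r_1}$. Define
\[
U^\varepsilon(x)=y(w,t,\varepsilon),\qquad U=U^0 .
\]
The inverse is analytic except when $\varepsilon=0$ and $x=0$. By Property 2.1, $U^\varepsilon$ is an analytic solution to (\ref{MSS}) in $B_{r_1}$ for $\varepsilon>0$, and $U$ is one in $B_{r_1}\setminus\{0\}$. The volumes of the graphs are uniformly bounded, because $D\Phi$ is bounded.

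\medskip
\noindent\textbf{Step 3.} We prove (b). Let $x^1,x^2\in B_{r_1}$ have parameters $(w_1,t_1)$ and $(w_2,t_2)$, with $|t_2|\leq|t_1|$. Put $v=w_1-w_2$ and
\[
\rho=\max(|w_1|,|w_2|)+(|t_1|+\varepsilon)^{1/M}.
\]
Proposition \ref{P} at height $t_1$ and the bound on $F_t$ give
\begin{equation}\label{inv}
\rho^M|v|\leq C|x^1-x^2| .
\end{equation}
Since $|v|\leq2\rho$ and $q-\alpha=M\alpha$, we have $\rho^{q-1}|v|\leq C(\rho^M|v|)^\alpha$. By (\ref{bounds}),
\begin{equation}\label{holder}
|U^\varepsilon(x^1)-U^\varepsilon(x^2)|\leq C\rho^{q-1}|v|+C|t_1-t_2|\leq C|x^1-x^2|^\alpha .
\end{equation}
For $t=\varepsilon=0$, (\ref{F}) gives $|x|=(1+o(1))|w|^N$ and $|U|=(1+o(1))|w|^q$. So the exponent $\alpha=q/N$ cannot be improved.

Letting $x^2\to x^1$ in (\ref{inv}) and in the first inequality of (\ref{holder}), we get $|DU|\leq C\rho^{q-N}$. The Jacobian of $(w,t)\mapsto x$ is at most $C\rho^{2M}$. Hence
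\[
\int_{B_{r_1}}|DU|^p\,dx\leq C\int\rho^{2M-p(N-q)}\,d\sigma\,d\tau\,dt .
\]
The set $\{\rho<\lambda\}$ has measure $C\lambda^{M+2}$. So the last integral is finite when $p(N-q)<3M+2$, that is, when $p<p_*$. As $U$ is continuous, and smooth away from one point, it lies in $W^{1,p}$ for these $p$.

\medskip
\noindent\textbf{Step 4.} We prove (a), using the parameters $(w,s)$ with $\varepsilon=0$. Since $\Phi=(0,s,w^q)+[q+1]$, the norm $|\Phi|$ is comparable to $|s|+|w|^q$ near the origin, and
\[
\lambda^{-q}\Phi(\lambda w,\lambda^qs)\to(0,s,w^q)\qquad\text{in }C^1_{\mathrm{loc}}\text{ as }\lambda\to0 .
\]
The map $\Phi$ is injective, and the limit map covers the plane $\{x'=0\}$ exactly $q$ times away from a line. By the area formula, the dilations of the graph of $U$ converge as varifolds to this plane with multiplicity $q$.

In particular, the graph has volume $O(\lambda^3)$ in the ambient ball of radius $\lambda$ about the origin. Cutting off a test vector field in that ball changes the first variation by $O(\lambda^2)$. So the graph is stationary across the origin. The same cutoff, applied to $2$-forms, shows that the graph has no boundary in $B_{r_1}\times\R^k$ as a current. For $k=4$ it is therefore a calibrated integral current, and it minimizes volume [HL].

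Replacing $U(x)$ by $U(r_1x)/r_1$ completes the proof of Theorem \ref{T1}.

\section{Open the branch point: proof of Theorem \ref{T2}}

Take the analytic solutions $U^\varepsilon$, $\varepsilon>0$, of Section 3. The volume bound was noted in Step 2 there, and the H\"older bound is (\ref{holder}). Since $\Phi$ is continuous in $\varepsilon$, (\ref{holder}) also gives $U^\varepsilon\to U$ uniformly, after a slight decrease of $r_1$.

Let $\delta=\varepsilon^{1/M}$. Let $P_0$ and $P_1$ be the points of the graph with parameters $(w,t)=(0,0)$ and $(\delta,0)$. Along the segment between these parameters we have $\delta\leq\rho\leq2\delta$. By (\ref{bounds}), $P_0$ and $P_1$ are joined in the graph by a path of length at most $C\delta^q$. This path shrinks to the origin as $\varepsilon\to0$.

At $P_1$, by (\ref{F}) and (\ref{bounds}), every tangent vector satisfies
\begin{equation}\label{P1}
|dx'|\leq C\delta^M|dw|+C\delta|dt|,\qquad|dy|\geq c\delta^{q-1}|dw|-C|dt| .
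\end{equation}
Taking $dt=0$ shows that $|DU^\varepsilon|\geq c\delta^{q-N}\to\infty$ there.

Let $\kappa(P)$ be the operator norm of $dx'$ on the tangent plane at $P$. The gradient of $\kappa$ along the graph is at most $C|A^\varepsilon|$. By (\ref{P1}), $|dx'|\leq C\delta(|dy|+|dt|)$ at $P_1$, so $\kappa(P_1)\leq C\delta$.

At $P_0$, Proposition \ref{P} gives $|F_\sigma|\geq c\varepsilon$. On the other hand, $DY(0)=0$ because $q\geq2$, so $|y_\sigma|\leq C\varepsilon$ by (\ref{F}). Hence $\kappa(P_0)\geq c$.

It follows that $|A^\varepsilon|\geq c\delta^{-q}$ somewhere on the path. Rescaling $B_{r_1}$ to $B_1$ finishes the proof.

\section{Tilt the Lawson-Osserman cone: proof of Theorem \ref{T3}}

We perturb the cone of [LO] by a Jacobi field of irrational degree, in the spirit of [CHS], using a reduction to ordinary differential equations as in [DY]. We then project so that the cone just acquires a vertical tangent.

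\medskip
\noindent\textbf{Step 1.} Identify $\R^4$ with $\C^2$ through $\zeta=(x_1+ix_2,x_3+ix_4)$, and write $x=r\omega$ with $|\omega|=1$. Define $H:S^3\to S^2$ and $P:S^3\to S^5$ by
\[
H=\left(2\zeta_1\bar\zeta_2,\ |\zeta_1|^2-|\zeta_2|^2\right),\qquad P=\left(\zeta_1^2,\ \sqrt2\,\zeta_1\zeta_2,\ \zeta_2^2\right).
\]
They stretch the Hopf fibers by the factors $0$ and $2$, and the orthogonal directions by $2$ and $\sqrt2$. So the volume of
\[
\Gamma=\left\{\big(x,\ f(r)H(\omega),\ h(r)P(\omega)\big)\right\}\subset\R^4\times\R^3\times\C^3
\]
is a constant multiple of
\begin{equation}\label{vol}
\int\sqrt{1+f'^2+h'^2}\,\left(r^2+4f^2+2h^2\right)\sqrt{r^2+4h^2}\;dr .
\end{equation}
The submanifold $\Gamma$ is invariant under the natural actions of $U(2)$ and of complex conjugation. The vectors fixed by the stabilizer of $\omega$ are spanned by $(\omega,0,0)$, $(0,H,0)$ and $(0,0,P)$, so the mean curvature lies in this span. Hence $\Gamma$ is minimal whenever $(f,h)$ solves the Euler--Lagrange equations of (\ref{vol}).

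The Lawson--Osserman cone is the solution $f=\frac{\sqrt5}2r$, $h=0$. The linearized equations there are
\[
r^2\dot f''+3r\dot f'+\tfrac34\dot f=0,\qquad r^2\dot h''+3r\dot h'-\tfrac{21}2\dot h=0 .
\]
Their solutions are spanned by $r^{-1/2},r^{-3/2}$ and by $r^d,r^{-d-2}$ respectively, where
\[
d=\tfrac12\sqrt{46}-1>1 .
\]
In the variable $\log r$, the vector $(f/r,f',h/r,h')$ satisfies a smooth autonomous system. The cone is a hyperbolic equilibrium whose only positive eigenvalue is $d-1$. Its unstable manifold provides a solution, for small $r>0$, with
\[
f=\tfrac{\sqrt5}2r+O(r^{2d-1}),\qquad h=r^d+O(r^{2d-1}),
\]
where both error terms have derivatives $O(r^{2d-2})$. The corresponding $\Gamma$ is a Lipschitz graph, analytic and minimal away from the origin. It is stationary by the cutoff argument of Section 3.

\medskip
\noindent\textbf{Step 2.} For $(x,y,z)\in\R^4\times\R^3\times\C^3$, let
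\[
\pi(x,y,z)=(\xi,x_2,x_3,x_4),\qquad\xi=x_1-\frac{y_1}{\sqrt5}+\frac{\operatorname{Re}z_2}{\sqrt2}.
\]
On $\Gamma$, as functions of $x$,
\begin{gather*}
\xi=x_1-\frac{x_1x_3+x_2x_4}{r}+r^{d-2}(x_1x_3-x_2x_4)+O(r^{2d-1}),\\
\partial_1\xi=a_0(\omega)+r^{d-1}a_1(\omega)+O(r^{2d-2}).
\end{gather*}
Here $a_1$ is smooth with $a_1(e_3)=1$, and
\[
a_0=1-\omega_3+\omega_1(\omega_1\omega_3+\omega_2\omega_4).
\]
If $\omega_3\leq0$, then $a_0\geq1/2$. If $\omega_3\geq0$, then
\[
|\omega_1\omega_2\omega_4|\leq\big((1-\omega_3^2)/3\big)^{3/2}\leq\tfrac25(1-\omega_3).
\]
So $a_0$ is comparable to $1-\omega_3=\frac12|\omega-e_3|^2$. For small $r$ we conclude that
\begin{equation}\label{jac}
c\left(|\omega-e_3|^2+r^{d-1}\right)\leq\partial_1\xi\leq C\left(|\omega-e_3|^2+r^{d-1}\right).
\end{equation}

Let $\gamma=2(d-1)/(d+1)$, so that $1/(1+\gamma)=\alpha$. The weighted geometric mean of $x_1^2/r^2$ and $r^{d-1}$, with weights $\frac{d-1}{d+1}$ and $\frac2{d+1}$, is $|x_1|^\gamma$. Thus $\partial_1\xi\geq c|x_1|^\gamma$, and $\xi$ increases by at least $c\ell^{1+\gamma}$ along any segment of length $\ell$ in the $x_1$ direction. Since $\xi$ is also Lipschitz, $\pi|_\Gamma$ is injective near the origin with a $C^\alpha$ inverse. By invariance of domain this inverse is defined in a neighborhood of $0$. It is analytic away from $0$, by (\ref{jac}).

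The map $\pi$ is the orthogonal projection onto $E=(\ker\pi)^\perp$ followed by a linear isomorphism. So near the origin $\Gamma$ is the graph of a $C^\alpha$ map $U:E\to E^\perp\cong\R^9$, analytic away from $0$.

Finally, consider the points of $\Gamma$ over $x=(\pm\ell,0,r,0)$, with $\ell=r^{(d+1)/2}$. They are at least $2\ell$ apart. By (\ref{jac}), their projections are at most $C\ell r^{d-1}=C\ell^{1/\alpha}$ apart. Letting $r\to0$ shows that $U$ is not $C^\beta$ for any $\beta>\alpha$. A dilation makes $B_1$ its domain, and Theorem \ref{T3} follows.

\end{document}
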